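\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\osc}{\operatorname{osc}}
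\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\eps}{\varepsilon}

\title{Donaldson's iteration towards the Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Donaldson's iteration on the sections of $kL$ is an algorithm for approximating constant scalar curvature K\"ahler metrics, and it has long been expected to discretize the Calabi flow. We prove this on every polarized manifold. If $k\to\infty$ and $m/2k^2\to t$, the $m$-th iterate converges smoothly to the Calabi flow at time $t$, as long as the flow is smooth. Although the flow can become singular, we show that the convergence persists for all time in the Mabuchi metric, the limit being the weak Calabi flow. The proof also extends Fine's theorem on the balancing flow past the first singular time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

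A basic problem in K\"ahler geometry is to recover the differential geometry of a polarized manifold from the linear algebra of its spaces of sections. Let $L$ be an ample line bundle on a compact complex manifold $X$ of dimension $n$, and let $h$ be a Hermitian metric on $L$ whose curvature form $\omega\in2\pi c_1(L)$ is K\"ahler. Put
$$
\cH:=\{u\in C^\infty(X,\RR)\mid\omega_u:=\omega+\ddc u>0\},\qquad \mu_u:=\frac{\omega_u^n}{\int_X\omega^n}.
$$
Let $R(u):=\tr_{\omega_u}\Ric(\omega_u)$ be the scalar curvature and $\bar R$ its average. The natural evolution towards a constant scalar curvature K\"ahler (cscK) metric is the Calabi flow \cite{Cal82}
\begin{equation}\label{eq:CF}
\partial_tc_t=R(c_t)-\bar R,\qquad c_0=u_0\in\cH .
\end{equation}

Donaldson \cite{Don01,Don05,Don09} proposed an algebraic route to cscK metrics. For large $k$, let $\cB_k$ be the space of Hermitian inner products on $H^0(X,kL)$ and let $N=\dim H^0(X,kL)$. Define $\Hilb_k:\cH\to\cB_k$ and $\FS_k:\cB_k\to\cH$ by
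$$
\Hilb_k(u)(s,s):=\int_X|s|^2_{h^k}e^{-ku}d\mu_u,\qquad
\FS_k(H):=\frac1k\log\Big(\frac1N\sum_i|s_i|^2_{h^k}\Big),
$$
where $(s_i)$ is an $H$-orthonormal basis. \emph{Donaldson's iteration} is the sequence
\begin{equation}\label{eq:ite}
u_{k,m+1}:=\FS_k\circ\Hilb_k(u_{k,m}),\quad m\in\NN,\qquad u_{k,0}:=u_0 .
\end{equation}
Equivalently, one iterates the map $T_k:=\Hilb_k\circ\FS_k$ of $\cB_k$, whose fixed points are the balanced metrics. For fixed $k$ the iteration converges when a balanced metric exists \cite{Don09,Sano06}. When $\mathrm{Aut}(X,L)$ is discrete and a cscK metric exists, balanced metrics exist for large $k$ and converge to it \cite{Don01}.

The link between \eqref{eq:CF} and \eqref{eq:ite} comes from the Bergman kernel expansion of Tian, Catlin, Zelditch and Lu; see \cite[Chapter 4]{MM07}.

\begin{lemma}\label{lem:TYZ}
There are smooth nonlinear differential operators $b_j$ on $\cH$, with $b_0=\frac12(R-\bar R)$, such that for all $q,r\in\NN$
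$$
\FS_k\circ\Hilb_k(w)=w+\sum_{j=0}^qk^{-j-2}b_j(w)+O(k^{-q-3})\quad\text{in }C^r,
$$
uniformly for $w$ in a compact subset of $\cH$.
\end{lemma}

So one step of \eqref{eq:ite} looks like an explicit Euler step for \eqref{eq:CF} of length
$$
\sigma_k:=\frac1{2k^2}.
$$
The expectation that these algebraic procedures approximate geometric flows goes back to Donaldson \cite{Don01,Don09}. We record it in the double scaling form used by Berman \cite{Ber13}.

\begin{conjecture}\label{conj}
If $k\to\infty$ and $m\sigma_k\to t$, then $u_{k,m}$ converges to the Calabi flow at time $t$.
\end{conjecture}

Berman \cite{Ber13} proved the analogous statement for the variants of \eqref{eq:ite} in which $\mu_u$ is replaced by a fixed or a canonical volume form. There the limit is the K\"ahler--Ricci flow, and Takahashi \cite{Tak18} showed that the convergence is smooth. These variants obey a maximum principle, which is not available for \eqref{eq:ite}. Fine \cite{Fine10} replaced \eqref{eq:ite} by an ordinary differential equation, the balancing flow, and proved that it converges to the Calabi flow while the latter is smooth. To our knowledge the conjecture was open for the iteration itself, even for short time. Our first result confirms it.

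\begin{theorem}\label{thm:smooth}
Assume that \eqref{eq:CF} has a smooth solution on $[0,t_*]$. Then for every $r\in\NN$ there is $C>0$ such that, for all large $k$,
$$
\|u_{k,m}-c_{m\sigma_k}\|_{C^r}\le \frac Ck\qquad\text{whenever }m\sigma_k\le t_* .
$$
\end{theorem}

A smooth solution always exists for a short time \cite{CH08}, but a recent preprint \cite{OAI26} constructs a finite time singularity on $\mathbb{CP}^{10}$. The iteration, on the other hand, never stops, and one can ask what it does after a singularity. Streets \cite{Str14,Str16} and Berman--Darvas--Lu \cite{BDL17} continued the flow to all $t\ge0$ as a curve in the completion $(\cE^2,d_2)$ of $\cH$ for the Mabuchi metric. This is the \emph{weak Calabi flow}, which we still denote by $c_t$. Our main result is that the iteration follows it for all time.

\begin{theorem}\label{thm:main}
For every polarized manifold $(X,L)$, every $u_0\in\cH$ and every $t_*>0$,
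$$
\lim_{k\to\infty}\ \max_{m\sigma_k\le t_*}d_2(u_{k,m},c_{m\sigma_k})=0 .
$$
\end{theorem}

No stability assumption is made, and there is no restriction on the automorphism group. Thus the continuation of the Calabi flow through its singularities can be computed by an explicit finite dimensional recursion.

Our approach is modelled on K. Zhang's study \cite{Zh23} of Rubinstein's Ricci iteration \cite{Rub08}, from which we take two ideas. The first is that the energy lost in one step controls a Bregman type distance between consecutive iterates. For $T_k$ the energy is the Chow norm and the distance is the log-determinant divergence. We show that this divergence also bounds the error in an evolution variational inequality, so the errors can be summed (Proposition \ref{prop:EVI}). The second is that an \emph{implicit} time step is an elliptic equation of twisted cscK type, to which the estimates of Chen--Cheng \cite{CC1,CC2} apply whether or not the flow is smooth.

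The main difficulty in Theorem \ref{thm:main} is that Lemma \ref{lem:TYZ} can be applied neither to the weak flow nor to the iterates, since we have no smooth bounds for either. We apply it only to the finitely many smooth potentials of an implicit scheme, and compare both the flow and the iteration with that scheme. Approximate smooth solutions of the implicit equation were recently constructed by Hisamoto \cite{His26}, in his proof of Donaldson's conjecture on the infimum of the Calabi functional; see also \cite{Zh26} for related work. We claim no priority for that ingredient, and include a short proof of the version we need.

\medskip
\textbf{Organization.} Notation and known results are collected in \S\ref{sec:functionals} and \S\ref{sec:metric}, together with two quantization lemmas. The variational inequality for the iteration is proved in \S\ref{sec:basic}, and the implicit scheme is constructed in \S\ref{sec:estimates}. We prove Theorem \ref{thm:main} in \S\ref{sec:long} and Theorem \ref{thm:smooth} in \S\ref{sec:smooth}. The balancing flow is treated in \S\ref{sec:balancing}.

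\section{Energy functionals}\label{sec:functionals}

Write $\tr_u:=\tr_{\omega_u}$ and $\Delta_u:=\tr_u\ddc$. For a closed real $(1,1)$-form $\chi$, let $\bar\chi$ be the average of $\tr_u\chi$. The functionals $E$, $\cJ^\chi$ and the K-energy $K$ vanish at $0$, and their variations in the direction $f$ are
$$
\int_Xf\,d\mu_u,\qquad\int_Xf(\tr_u\chi-\bar\chi)\,d\mu_u,\qquad\int_Xf(\bar R-R(u))\,d\mu_u .
$$
The functional $E$ is increasing and concave, $\cJ^\omega=I-J\ge0$, and
$$
K=\Ent-\cJ^{\Ric(\omega)},\qquad \Ent(u):=\int_X\log\frac{\omega_u^n}{\omega^n}\,d\mu_u\ge0 .
$$

We turn to $\cB_k$. Put $\Tr:=N^{-1}\tr$. A tangent vector at $H\in\cB_k$ is an $H$-self-adjoint endomorphism $A$, and we set
$$
\langle A,B\rangle:=\Tr AB,\qquad \exp_HA:=H(e^{-kA}\cdot,\cdot),\qquad\log_H:=\exp_H^{-1}.
$$
Let $\|A\|_p:=(\Tr|A|^p)^{1/p}$ for $p=1,2$, and let $\|A\|_\infty$ be the operator norm. Each $d_{k,p}(H,G):=\|\log_HG\|_p$ is a distance on $\cB_k$ (see \cite[Chapter 6]{Bha07}). We write $d_k:=d_{k,2}$, so that $d_{k,1}\le d_k\le d_{k,\infty}\le\sqrt N\,d_k$. The distance $d_k$ is Riemannian with nonpositive curvature, which gives
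\begin{equation}\label{eq:cos}
2\langle\log_GH,\log_GH'\rangle\ge d_k(G,H)^2+d_k(G,H')^2-d_k(H,H')^2 .
\end{equation}

With determinants taken in a fixed basis, define
$$
E_k(H):=-\frac1{kN}\log\det H,\qquad Z_k(H):=2k\big(E(\FS_k(H))-E_k(H)\big).
$$
The functional $Z_k$ is the logarithm of the Chow norm. It is unchanged when $H$ is multiplied by a constant. Define the positive $H$-self-adjoint endomorphism $M=M(H)$ by
$$
T_k(H)=H(M\cdot,\cdot).
$$

Let $u_s:=\FS_k(\exp_H sA)$ and $u=\FS_k(H)$. If $(s_i)$ is an $H$-orthonormal basis of eigenvectors of $A$, with eigenvalues $a_i$, put $\widehat A:=\sum a_i|s_i|^2/\sum|s_i|^2$. The path $u_s$ is a subgeodesic, and at $s=0$
\begin{equation}\label{eq:symbol}
\dot u=\widehat A,\qquad \ddot u=k\big(\widehat{A^2}-\widehat A^{\,2}\big)\ge|\partial\widehat A|^2_{\omega_u},\qquad\int_X\widehat A\,d\mu_u=\Tr AM .
\end{equation}
Since $E_k(\exp_HA)=E_k(H)+\Tr A$, one obtains the following well known facts \cite{Don05}.

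\begin{lemma}\label{lem:Z}
One has $\Tr M=1$ and $\nabla Z_k(H)=2k(M-I)$. Moreover $Z_k$ is convex:
$$
Z_k(G)\ge Z_k(H)+\langle\nabla Z_k(H),\log_HG\rangle\qquad\text{for all }G,H\in\cB_k .
$$
\end{lemma}

Given $w\in\cH$ and $G=\Hilb_k(w)$, define the Bergman function $\rho_k(w)$ and the Toeplitz operator $\Op(f)$ of a function $f$ by
$$
\rho_k(w):=e^{k(\FS_k(G)-w)},\qquad G(\Op(f)s,s):=\int_Xf|s|^2_{h^k}e^{-kw}d\mu_w .
$$
The map $\Op$ is positive and unital, and $\Tr\Op(f)=\int_Xf\rho_k(w)\,d\mu_w$.

\begin{lemma}\label{lem:asymp}
Let $v,w\in\cH$ and $G=\Hilb_k(w)$.
\begin{enumerate}
\item One has $\|\nabla Z_k(G)-\Op(\bar R-R(w))\|_\infty\le C_w/k$, where $C_w$ is uniform on compact subsets of $\cH$. In particular, after enlarging $C_w$,
\begin{equation}\label{eq:lower}
Z_k(H)\ge Z_k(G)-C_w\,d_{k,1}(G,H)\qquad\text{for all }H\in\cB_k .
\end{equation}
\item As $k\to\infty$,
\begin{gather*}
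E_k(\Hilb_k(v))-E_k(G)\to E(v)-E(w),\\
Z_k(\Hilb_k(v))-Z_k(G)\to K(v)-K(w).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w'=\FS_k(G)$. By Lemma \ref{lem:TYZ}, $w'-w=O(k^{-2})$ in $C^2$ and $\rho_k(w)=1+\frac1{2k}(R(w)-\bar R)+O(k^{-2})$. Since $M(G)=\Op(\rho_k(w)^{-1}\mu_{w'}/\mu_w)$, the first assertion follows from Lemma \ref{lem:Z}.

Along a smooth path $w_s$ in $\cH$ we have
$$
\frac d{ds}E_k(\Hilb_k(w_s))=\int_X\Big(\dot w_s-\frac1k\Delta_{w_s}\dot w_s\Big)\rho_k(w_s)\,d\mu_{w_s}.
$$
So the derivative of $2k(E(w_s)-E_k(\Hilb_k(w_s)))$ is $\frac d{ds}K(w_s)+O(k^{-1})$. As $2k(E(w')-E(w))=O(k^{-1})$, and likewise for $v$, the second assertion follows.
\end{proof}

\section{The metric completion}\label{sec:metric}

By Chen \cite{Chen00}, any $w,v\in\cH$ are joined by a weak geodesic $\gamma_s$, $s\in[0,1]$. It is $C^1$ up to the boundary, and it is the largest subgeodesic with these endpoints. We write $\xi(w,v):=\dot\gamma_0$ for its initial velocity, and $d_1,d_2$ for the distances of \cite{Chen00,Dar15}. We need the following known properties.

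\begin{lemma}\label{lem:geod}
Let $w,v\in\cH$ and $\xi=\xi(w,v)$.
\begin{enumerate}
\item (\cite{Chen00,Dar15}) One has $\inf_X(v-w)\le\xi\le v-w$, and $\xi(w+s,v)=\xi-s$ for $s\in\RR$. Moreover
$$
E(v)-E(w)=\int_X\xi\,d\mu_w,\qquad d_p(w,v)^p=\int_X|\xi|^pd\mu_w\quad(p=1,2).
$$
In particular $d_1(w,v)=E(v)-E(w)$ if $w\le v$.
\item (\cite{Chen00}) For smooth $f$,
$$
\frac d{d\eps}\Big|_{\eps=0}\frac12d_2(w+\eps f,v)^2=-\int_Xf\xi\,d\mu_w .
$$
\item (\cite{BB17,CC2}) If $\chi\ge0$, then
$$
(K+\cJ^\chi)(v)\ge(K+\cJ^\chi)(w)+\int_X\xi\,(\bar R-R(w)+\tr_w\chi-\bar\chi)\,d\mu_w .
$$
\item (\cite{Dar15,CC2}) One has $\sup_Xw\le C(1+d_1(0,w))$, and $|\cJ^\chi(w)|\le C_\chi(1+d_1(0,w))$ for any $\chi$.
\item (\cite{CS12,Bern18}) One has $d_k(\Hilb_k(w),\Hilb_k(v))\to d_2(w,v)$ as $k\to\infty$.
\end{enumerate}
\end{lemma}

The next statement contains all that we use about the weak Calabi flow.

\begin{theorem}[\cite{Str14,Str16,BDL17}]\label{thm:weak}
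The K-energy extends to a functional $K:\cE^2\to(-\infty,\infty]$, and every $y\in\cE^2$ is a $d_2$-limit of potentials $y_i\in\cH$ with $K(y_i)\to K(y)$. The weak Calabi flow is a continuous curve $c_t\in\cE^2$, $t\ge0$, with $K(c_t)\le K(u_0)$. It agrees with the smooth flow while the latter exists, and for $y\in\cH$ and $t\le t'$ it satisfies
\begin{equation}\label{eq:EVIflow}
\tfrac12d_2(c_{t'},y)^2-\tfrac12d_2(c_t,y)^2\le(t'-t)\big(K(y)-K(c_{t'})\big).
\end{equation}
\end{theorem}

We now prove two quantization lemmas. The first shows that a bound on the Chow norm lets one pass from $\cB_k$ back to $\cH$.

\begin{lemma}\label{lem:FS}
Let $w\in\cH$, $G=\Hilb_k(w)$ and $B>0$. There is $C=C(w,B)$ such that, for large $k$, every $H\in\cB_k$ with $d_{k,1}(G,H)\le B$ and $Z_k(H)\le Z_k(G)+B$ satisfies
$$
\sup_X\FS_k(H)\le C,\qquad d_2(\FS_k(G),\FS_k(H))^2\le\Big(1+\frac Ck\Big)d_k(G,H)^2+\frac Ck .
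$$
\end{lemma}

\begin{proof}
Put $A=\log_GH$, $y_0=\FS_k(G)$, $y_1=\FS_k(H)$ and $\xi=\xi(y_0,y_1)$. All integrals over $X$ are taken against $\mu_{y_0}$. For $s\in\RR$ let $H^s:=\exp_G(\min(A,s))$ and $y^s:=\FS_k(H^s)$. Then $y^s\le y_0+s$ and $y^s\le y_1$. By Lemma \ref{lem:geod}(1) and the triangle inequality for $d_1$,
$$
\int_X|\xi-s|\le E(y_0)+s+E(y_1)-2E(y^s).
$$
Subtracting $\int_X(\xi-s)=E(y_1)-E(y_0)-s$ gives
$$
\int_X(s-\xi)_+\le E(y_0)+s-E(y^s)=\Tr(s-A)_++\frac{Z_k(G)-Z_k(H^s)}{2k}.
$$
Now $H^s$ is a multiple of $\exp_G(-(s-A)_+)$. So \eqref{eq:lower} yields
\begin{equation}\label{eq:neg}
\int_X(s-\xi)_+\le\Big(1+\frac{C_w}k\Big)\Tr(s-A)_+ .
\end{equation}
Since $\int_X\xi=E(y_1)-E(y_0)\le\Tr A+B/k$, we also get
\begin{equation}\label{eq:pos}
\int_X(\xi-s)_+\le\Tr(A-s)_++\frac{C_w}k\Tr(s-A)_++\frac Bk .
\end{equation}
Taking $s=0$ in both inequalities gives $d_1(y_0,y_1)\le C$. As $y_0\to w$ uniformly, Lemma \ref{lem:geod}(4) gives $\sup_Xy_1\le C$, and then $\xi\le y_1-y_0\le C_1$ for some $C_1>0$. To conclude, integrate \eqref{eq:neg} over $s\in(-\infty,0]$ and \eqref{eq:pos} over $s\in[0,C_1]$, and add. On the second interval $\Tr(s-A)_+\le C_1+B$.
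\end{proof}

The second lemma quantizes one implicit step. Statements of this kind go back to \cite{CS12,Bern18}.

\begin{lemma}\label{lem:step}
Let $w,v\in\cH$, $G=\Hilb_k(w)$, $G^-=\Hilb_k(v)$ and $\tau>0$. Then
$$
\limsup_{k\to\infty}\|\log_GG^--\tau\nabla Z_k(G)\|_2\le\|\xi(w,v)-\tau(\bar R-R(w))\|_{L^2(\mu_w)} .
$$
\end{lemma}

\begin{proof}
Put $f=\bar R-R(w)$, $\xi=\xi(w,v)$ and $A=\log_GG^-$. By Lemma \ref{lem:asymp} we may replace $\nabla Z_k(G)$ by $\Op(f)$. We have $\|A\|_2\to\|\xi\|_{L^2}$ by Lemma \ref{lem:geod}(5), and $\|\Op(f)\|_2^2\le\Tr\Op(f^2)\to\|f\|^2_{L^2}$. So it suffices to prove that
\begin{equation}\label{eq:angle}
\liminf_{k\to\infty}\langle A,\Op(f)\rangle\ge\int_Xf\xi\,d\mu_w .
\end{equation}

For small $\eps>0$ let $w_\eps=w+\eps f$, $G_\eps=\Hilb_k(w_\eps)$ and $A_\eps=\log_GG_\eps$. Then
$$
A_\eps=-\frac1k\log\Op(e^{-kg}),\qquad g:=\eps f-\frac1k\log\frac{\mu_{w_\eps}}{\mu_w}.
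$$
The logarithm is operator concave, so Jensen's operator inequality \cite[Chapter 2]{Bha07} gives $P:=\Op(g)-A_\eps\ge0$. We have $\|P\|_\infty\le2\|g\|_{C^0}\le C(\eps+k^{-1})$. By Lemma \ref{lem:asymp}(2),
$$
\lim_{k\to\infty}\Tr P=\eps\int_Xf\,d\mu_w-\big(E(w_\eps)-E(w)\big)=O(\eps^2).
$$
Since $\|P\|_2^2\le\|P\|_\infty\Tr P$, we obtain $\limsup_k\|A_\eps-\eps\Op(f)\|_2\le C\eps^{3/2}$. Combining this with \eqref{eq:cos} and Lemma \ref{lem:geod}(5),
$$
\eps\liminf_{k\to\infty}\langle A,\Op(f)\rangle\ge\tfrac12d_2(w,v)^2-\tfrac12d_2(w_\eps,v)^2-C\eps^{3/2}.
$$
Divide by $\eps$ and let $\eps\to0$. By Lemma \ref{lem:geod}(2) we get \eqref{eq:angle}.
\end{proof}

\section{Basic properties of Donaldson's iteration}\label{sec:basic}

In this section we show that the iteration obeys a discrete form of \eqref{eq:EVIflow}. Put
$$
D(H):=\Tr(M-I-\log M)=-\Tr\log M\ge0 .
$$
This is the log-determinant divergence between $H$ and $T_k(H)$. It plays the part of $J(u_{i+1},u_i)$ in \cite[\S6]{Zh23}. The next lemma is contained in \cite{Don05}.

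\begin{lemma}\label{lem:drop}
For every $H\in\cB_k$ one has $Z_k(H)-Z_k(T_kH)\ge2D(H)$.
\end{lemma}

\begin{proof}
Let $u=\FS_k(H)$ and $u'=\FS_k(T_kH)=u+\frac1k\log\rho_k(u)$. By concavity of $E$ and Jensen's inequality,
$$
E(u')-E(u)\le\frac1k\int_X\log\rho_k(u)\,d\mu_u\le\frac1k\log\int_X\rho_k(u)\,d\mu_u=0 .
$$
It remains to note that $k(E_k(T_kH)-E_k(H))=D(H)$.
\end{proof}

The following inequality is the key to Theorem \ref{thm:main}. Its point is that only a one-sided bound on $H$ and $T_kH$ is needed. The proof uses concavity relative to $\log\det$, in the spirit of \cite{BBT17}.

\begin{proposition}\label{prop:EVI}
Let $G,H\in\cB_k$ and $H'=T_k(H)$. Assume that $G\le e^bH$ and $G\le e^bH'$ for some $b\ge0$. Then
\begin{multline*}
\tfrac12d_k(H',G)^2-\tfrac12d_k(H,G)^2\\
\le\sigma_k\big(Z_k(G)-Z_k(H')\big)+\sigma_kb\big(Z_k(H)-Z_k(H')\big).
\end{multline*}
\end{proposition}

\begin{proof}
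Write $H=G(P\cdot,\cdot)$ and $H'=G(P'\cdot,\cdot)$. Then $P,P'$ are $G$-self-adjoint with spectra in $[e^{-b},\infty)$, and
$$
P'=PM,\qquad\log_HG=\frac1k\log P .
$$
The function $\phi(x):=\frac12\log^2x+(1+b)\log x$ satisfies $\phi''(x)=-(b+\log x)/x^2$, so it is concave on $[e^{-b},\infty)$. Hence $\Tr\phi$ is concave on self-adjoint operators with spectrum in this interval, and
\begin{align*}
\Tr\phi(P')-\Tr\phi(P)&\le\Tr\phi'(P)(P'-P)\\
&=\Tr(\log P+1+b)(M-I).
\end{align*}
By Lemma \ref{lem:Z}, the right hand side equals $\frac12\langle\nabla Z_k(H),\log_HG\rangle$ and is at most $\frac12(Z_k(G)-Z_k(H))$. The left hand side equals
$$
\frac{k^2}2\big(d_k(H',G)^2-d_k(H,G)^2\big)-(1+b)D(H).
$$
Dividing by $k^2$ and using Lemma \ref{lem:drop}, we conclude.
\end{proof}

From now on we write
$$
H_m:=\Hilb_k(u_{k,m}),\qquad\text{so that}\quad H_{m+1}=T_k(H_m),\quad u_{k,m+1}=\FS_k(H_m).
$$

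\begin{proposition}\label{prop:bounds}
Fix $t_*>0$. There is $C=C(u_0,t_*)$ such that, for large $k$ and $m\sigma_k\le t_*$,
$$
0\le Z_k(H_0)-Z_k(H_m)\le C,\qquad d_k(H_0,H_m)\le C .
$$
Moreover, for each $w\in\cH$ there are numbers $a_m\ge0$ with $\sum a_m\le C(w,u_0,t_*)/k$ such that $G=\Hilb_k(w)$ satisfies, for $(m+1)\sigma_k\le t_*$,
\begin{equation}\label{eq:EVIite}
\tfrac12d_k(H_{m+1},G)^2-\tfrac12d_k(H_m,G)^2\le\sigma_k\big(Z_k(G)-Z_k(H_{m+1})\big)+a_m .
\end{equation}
\end{proposition}

\begin{proof}
Put $\delta_m:=Z_k(H_0)-Z_k(H_m)$. By Lemma \ref{lem:drop}, $\delta_m\ge2\sum_{i<m}D(H_i)$. For real $x$ one has $|x|\le C(\sqrt\varphi+\varphi)$ with $\varphi=e^x-1-x$. Therefore
$$
d_{k,1}(H_i,H_{i+1})=\frac1k\Tr|\log M(H_i)|\le\frac Ck\Big(\sqrt{D(H_i)}+D(H_i)\Big).
$$
Summing over $i$ and using \eqref{eq:lower} at $H_0$, we get
$$
\delta_m\le C\,d_{k,1}(H_0,H_m)\le\frac Ck\Big(\sqrt{m\delta_m}+\delta_m\Big).
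$$
Since $m\le2t_*k^2$, both $\delta_m$ and $d_{k,1}(H_0,H_m)$ are bounded for large $k$. By Lemma \ref{lem:FS}, $\sup_X\FS_k(H_m)\le C$.

A section $s$ with $H_m(s,s)=1$ satisfies $|s|^2_{h^k}\le Ne^{k\FS_k(H_m)}$. Hence $G\le e^bH_m$ with $b=C(w,u_0,t_*)k$. Proposition \ref{prop:EVI} now gives \eqref{eq:EVIite} with $a_m=\sigma_kb(\delta_{m+1}-\delta_m)$, and these numbers have the stated sum. Finally, summing \eqref{eq:EVIite} with $G=H_0$ bounds $d_k(H_0,H_m)$.
\end{proof}

\section{A priori estimates of the implicit scheme}\label{sec:estimates}

An implicit step of length $\tau$ for the Calabi flow, starting from $v$, is a solution $w$ of $\xi(w,v)=\tau(\bar R-R(w))$. In this section we solve this equation up to a small error. As explained in the introduction, the result is a variant of the construction in \cite{His26}, which also uses a degree argument.

\begin{proposition}\label{prop:implicit}
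For every $v\in\cH$ and $\tau,\eta>0$ there is $w\in\cH$ such that
$$
\|\xi(w,v)-\tau(\bar R-R(w))\|_{C^0}\le\eta .
$$
\end{proposition}

Throughout this section we replace $\omega$ by $\omega_v$, so that $v=0$. For $w\in\cH$ we define $F$ by $\omega_w^n=e^F\omega^n$. We rely on the following estimate.

\begin{theorem}[Chen--Cheng \cite{CC1,CC2}]\label{thm:CC}
Let $w\in\cH$ with $\sup_Xw=0$ satisfy $\Delta_wF=-f+\tr_w\beta$, where $f$ is a smooth function and $\beta$ a smooth closed real $(1,1)$-form. For each $p<\infty$, the norms $\|w\|_{W^{4,p}}$ and $\|F\|_{W^{2,p}}$ are bounded in terms of $X,\omega,p$ and upper bounds for $\Ent(w)$, $\|f\|_{C^0}$ and $\|\beta\|_{C^0}$.
\end{theorem}

At first we will only have an upper bound for $f$. This is enough for the $C^0$ estimate. The proof below is the auxiliary Monge--Amp\`ere argument of \cite{CC1}, combined with an envelope as in \cite{GL25}.

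\begin{lemma}\label{lem:C0}
Let $w\in\cH$ and $B\ge1$. If $\Ent(w)\le B$ and $\Delta_wF\ge-B(1+\tr_w\omega)$, then $\osc_Xw\le C(X,\omega,B)$.
\end{lemma}

\begin{proof}
Normalize $\sup_Xw=0$. By \cite{Yau78} there is $\psi\in\cH$ with $\sup_X\psi=0$ and
$$
\omega_\psi^n=a^{-1}\sqrt{1+F^2}\,\omega_w^n,\qquad a:=\int_X\sqrt{1+F^2}\,d\mu_w\le C .
$$
By \cite{Tian87} we can fix $\eps\in(0,\frac12)$, depending only on $X,\omega,B$, such that $\int_Xe^{-4B\eps\psi}\omega^n\le C$.

We claim that $w\ge\eps\psi-C$. Let $y$ be the largest $\omega$-psh function below $(w-\eps\psi)/(1-\eps)$, and let $S$ be the contact set. By \cite{Ber19}, $y$ has bounded Laplacian and $\omega_y^n$ is carried by $S$. Almost everywhere on $S$ we have $\omega_w=\eps\omega_\psi+(1-\eps)\omega_y$, and hence
$$
\eps^n\omega_\psi^n+(1-\eps)^n\omega_y^n\le\omega_w^n .
$$
The first term shows that $F\le C$ almost everywhere on $S$. The second then gives $\omega_y^n\le C\,\mathbf 1_S\,\omega^n$. It follows that $\osc_Xy\le C$ by \cite{Kol98}, and that $S$ has volume at least $1/C$. Since $\int_X|w|\omega^n\le C$, there is a point of $S$ where $w\ge-C$. At that point $y\ge2w\ge-C$. So $y\ge-C$ everywhere, which proves the claim.

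Now put $Q:=F+2B(\eps\psi-w)$. Since $2B(1-\eps)\ge B$,
\begin{align*}
\Delta_wQ&\ge-B(1+2n)+2B\eps\tr_w\omega_\psi\\
&\ge-B(1+2n)+2B\eps n\big(a^{-1}\sqrt{1+F^2}\big)^{1/n}.
\end{align*}
So $F\le C$ at a maximum point of $Q$, and the claim gives $Q\le C$. Thus $F\le C-2B\eps\psi$, so $e^F$ is bounded in $L^2$. We conclude by \cite{Kol98}.
\end{proof}

Next we replace $\xi(w,0)$ by a smooth function. Let $\cU$ be the open subset of $C^2(X,\RR)$ on which $\omega_w>0$.

\begin{lemma}\label{lem:zeta}
There is a continuous map $\zeta:\cU\to C^\infty(X,\RR)$ such that $\int_X\zeta(w)d\mu_w=0$ for all $w\in\cU$, and $\|\zeta(w)-\xi(w,0)\|_{C^0}\le\eta$ for all $w\in\cH$ with $E(w)=0$.
\end{lemma}

\begin{proof}
Let $w\ne w'$ be smooth potentials in a small $C^2$-ball around a given point of $\cU$. Put $\eps=C_1\|w-w'\|_{C^2}$, with $C_1$ so large that $w'':=w+(w'-w)/\eps$ lies in $\cH$. Shrinking the ball we have $\eps<1$, and $w''$ is uniformly bounded. The convex combination, with weights $1-\eps$ and $\eps$, of the geodesics from $w$ and from $w''$ to $0$ is a subgeodesic from $w'$ to $0$. By maximality,
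$$
\xi(w',0)\ge(1-\eps)\xi(w,0)+\eps\,\xi(w'',0)\ge\xi(w,0)-C\eps .
$$
By symmetry, $w\mapsto\xi(w,0)\in C^0$ is Lipschitz on the smooth potentials of this ball.

Hence $\cU$ is covered by open sets $U$, each with a smooth function $\zeta_U$ such that $\|\xi(w,0)-\zeta_U\|_{C^0}\le\eta/2$ for $w\in U\cap\cH$. Glue the $\zeta_U$ by a locally finite partition of unity on the metric space $\cU$, and subtract the $\mu_w$-mean. If $w\in\cH$ and $E(w)=0$, then $\xi(w,0)$ has mean zero, so the subtracted constant has modulus at most $\eta/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:implicit}]
Choose $\Lambda>0$ such that $\chi:=\Ric(\omega)+\Lambda\omega>0$. Fix $\alpha\in(0,1)$, and let $\mathcal X$ be the Banach space of $g\in C^{3,\alpha}(X,\RR)$ with $\int_Xg\,\omega^n=0$. For $g\in\mathcal X$, the Aubin--Yau theorem \cite{Aub78,Yau78} gives a unique $w\in C^{5,\alpha}\cap\cU$ with
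$$
F=\Lambda w+g+\mathrm{const},\qquad E(w)=0 .
$$
It depends continuously on $g$. When $g$ stays bounded, $w$ is bounded in $C^{5,\alpha}$ and $\omega_w\ge\omega/C$, so $w$ stays in a compact subset of $\cU$. Taking the Laplacian of this equation gives
\begin{equation}\label{eq:Rg}
R(w)-\bar R=-\Delta_wg+\tr_w\chi-\bar\chi .
\end{equation}
Define $\mathcal S(g)\in\mathcal X$ by
$$
\Delta_w\mathcal S(g)=\tr_w\chi-\bar\chi+\tau^{-1}\zeta(w).
$$
The right hand side has mean zero, and Schauder theory shows that $\mathcal S:\mathcal X\to\mathcal X$ is continuous and compact.

Suppose that $g=s\,\mathcal S(g)$ with $s\in(0,1]$. By bootstrapping, $g$ and $w$ are smooth. By \eqref{eq:Rg}, $w$ solves the twisted equation
\begin{equation}\label{eq:path}
\bar R-R(w)+(1-s)(\tr_w\chi-\bar\chi)=\frac s\tau\,\zeta(w).
\end{equation}
For $s=1$ this is the assertion of the proposition, by Lemma \ref{lem:zeta}. By the Leray--Schauder fixed point theorem, it remains to bound $g$ independently of $s$.

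Put $d:=d_2(0,w)$. We apply Lemma \ref{lem:geod}(3) to the functional
$$
K+\cJ^{(1-s)\chi}=\Ent+(1-s)\Lambda\cJ^\omega-s\cJ^{\Ric(\omega)} .
$$
Using \eqref{eq:path}, $\cJ^\omega\ge0$ and Lemma \ref{lem:geod}(4), we get
\begin{align*}
0&\ge\Ent(w)-sC(1+d)+\frac s\tau\int_X\zeta(w)\,\xi(w,0)\,d\mu_w\\
&\ge\Ent(w)+s\Big(\frac{d^2-\eta d}\tau-C(1+d)\Big).
\end{align*}
Since $\Ent(w)\ge0$ and $s>0$, this bounds $d$, and then $\Ent(w)$. So $\sup_Xw\le C$, and
$$
\zeta(w)\ge\xi(w,0)-\eta\ge-\sup_Xw-\eta\ge-C .
$$
Equation \eqref{eq:path} can be written as
$$
\Delta_wF=\tr_w\big(\Ric(\omega)-(1-s)\chi\big)-\bar R+(1-s)\bar\chi+\frac s\tau\,\zeta(w).
$$
Therefore Lemma \ref{lem:C0} applies. As $E(w)=0$, it gives $\|w\|_{C^0}\le C$, and hence $\|\zeta(w)\|_{C^0}\le C$ by Lemma \ref{lem:geod}(1).

Now Theorem \ref{thm:CC} bounds $w$ in $C^{3,\alpha}$ and $F$ in $C^0$. So $w$ stays in a compact subset of $\cU$, on which $\zeta$ is bounded in every $C^r$. The equation $\Delta_wg=s(\tr_w\chi-\bar\chi+\tau^{-1}\zeta(w))$ is then uniformly elliptic, with coefficients and right hand side bounded in $C^{1,\alpha}$. This bounds $g$ in $C^{3,\alpha}$ and finishes the proof.
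\end{proof}

\section{Long time convergence of Donaldson's iteration}\label{sec:long}

We compare two discrete schemes by the interpolation argument of \cite[Chapter 4]{AGS08}.

\begin{lemma}\label{lem:compare}
Let $(Y,d)$ be a metric space, $\Phi:Y\to\RR$ a function, $l,p\ge1$ integers, $\sigma>0$ and $\tau=l\sigma$. Let $x_0,\dots,x_{lp}$ and $y_0,\dots,y_p$ be points of $Y$ with $x_0=y_0$. Assume that there are $a_i\ge0$ and $\delta\ge0$ such that, for all indices,
\begin{align*}
\tfrac12d(x_{i+1},y_j)^2-\tfrac12d(x_i,y_j)^2&\le\sigma\big(\Phi(y_j)-\Phi(x_{i+1})\big)+a_i,\\
\tfrac12d(y_{j+1},x_i)^2-\tfrac12d(y_j,x_i)^2&\le\tau\big(\Phi(x_i)-\Phi(y_{j+1})\big)+\delta .
\end{align*}
Then for $i=(j+\theta)l$, with $0\le j<p$ and $0\le\theta\le1$,
\begin{multline*}
\frac{1-\theta}2d(x_i,y_j)^2+\frac\theta2d(x_i,y_{j+1})^2\\
\le\tau\max_{0\le j'\le p}\big(\Phi(y_0)-\Phi(y_{j'})\big)+\sum_{i'} a_{i'}+p\delta .
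\end{multline*}
\end{lemma}

\begin{proof}
Call the left hand side $\Theta_i$. It is well defined when $l$ divides $i$, and $\Theta_0=0$. To pass from $i$ to $i+1$ when $\theta<1$, first replace $x_i$ by $x_{i+1}$ and then increase $\theta$ by $1/l$. The two hypotheses bound these two changes, and the terms $\Phi(x_{i+1})$ cancel. We get
$$
\Theta_{i+1}-\Theta_i\le\sigma(1-\theta)\big(\Phi(y_j)-\Phi(y_{j+1})\big)+a_i+\delta/l .
$$
For fixed $j$, the coefficients $\sigma(1-\theta)$ add up to $\kappa:=(\tau+\sigma)/2\le\tau$. So the sum of the first terms, up to a given index, is $\kappa$ times a convex combination of $\Phi(y_0)-\Phi(y_j)$ and $\Phi(y_0)-\Phi(y_{j+1})$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a large integer $p$ and put $\tau:=(t_*+1)/p\le1$. In this proof $C$ depends only on $(X,L,h)$, $u_0$ and $t_*$. The integer $k$ is taken large depending on $\tau$.

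By Proposition \ref{prop:implicit} there are $w_0=u_0,w_1,\dots,w_p\in\cH$ with
$$
\|\xi(w_{j+1},w_j)-\tau(\bar R-R(w_{j+1}))\|_{C^0}\le\tau^2 .
$$
Put $G_j:=\Hilb_k(w_j)$, so that $G_0=H_0$. Let $l:=\lfloor\tau/\sigma_k\rfloor$ and $\tau_k:=l\sigma_k$. Since $\tau_k\to\tau$, Lemmas \ref{lem:step} and \ref{lem:asymp} give
$$
\|\log_{G_{j+1}}G_j-\tau_k\nabla Z_k(G_{j+1})\|_2\le2\tau^2 .
$$
Pair this vector with $\log_{G_{j+1}}H$, for any $H\in\cB_k$. By Lemma \ref{lem:Z} and \eqref{eq:cos},
\begin{multline}\label{eq:EVIG}
\tfrac12d_k(G_{j+1},H)^2-\tfrac12d_k(G_j,H)^2\\
\le\tau_k\big(Z_k(H)-Z_k(G_{j+1})\big)+2\tau^2d_k(G_{j+1},H).
\end{multline}
Take $H=H_0$ and put $r_j:=d_k(G_j,H_0)$. By \eqref{eq:lower} at $H_0$ we get $r_{j+1}^2-r_j^2\le C\tau r_{j+1}$, so $r_{j+1}\le r_j+C\tau$. Hence
\begin{equation}\label{eq:Gbound}
d_k(G_j,H_0)\le C,\qquad Z_k(H_0)-Z_k(G_j)\le C\qquad(0\le j\le p).
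\end{equation}

We first compare the $w_j$ with the flow. Take $H=\Hilb_k(y)$ in \eqref{eq:EVIG}, with $y\in\cH$, and let $k\to\infty$. By Lemmas \ref{lem:asymp}(2) and \ref{lem:geod}(5),
$$
\tfrac12d_2(w_{j+1},y)^2-\tfrac12d_2(w_j,y)^2\le\tau\big(K(y)-K(w_{j+1})\big)+2\tau^2d_2(w_{j+1},y).
$$
By Theorem \ref{thm:weak} this extends to all $y\in\cE^2$. In the same way \eqref{eq:Gbound} gives $d_2(w_j,u_0)\le C$ and $K(u_0)-K(w_j)\le C$. The flow is bounded on $[0,t_*+1]$ and satisfies \eqref{eq:EVIflow}. So Lemma \ref{lem:compare} applies on $\{K<\infty\}$, with one substep, $x_i=c_{i\tau}$, $y_j=w_j$, $a_i=0$ and $\delta=C\tau^2$. It gives
\begin{equation}\label{eq:wc}
d_2(c_{j\tau},w_j)^2\le C\tau\qquad(0\le j\le p).
\end{equation}

Next we compare the $G_j$ with the iteration. Apply Proposition \ref{prop:bounds} on $[0,t_*+1]$ to each $w_j$, and add up the corresponding errors. Then \eqref{eq:EVIite} holds for all the $G_j$, with $\sum a_m\to0$ as $k\to\infty$. Also $d_k(G_j,H_m)\le C$, so \eqref{eq:EVIG} holds at $H=H_m$ with last term at most $C\tau^2$. We apply Lemma \ref{lem:compare} in $\cB_k$, with $\Phi=Z_k$, $x_i=H_i$, $y_j=G_j$ and steps $\sigma_k,\tau_k$. Since $p\tau_k>t_*$, it shows that for every $m$ with $m\sigma_k\le t_*$ there is $j$ with
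\begin{equation}\label{eq:HG}
|j\tau-m\sigma_k|\le2\tau,\qquad d_k(H_m,G_j)^2\le C\tau .
\end{equation}

By Lemma \ref{lem:drop} and \eqref{eq:Gbound}, $Z_k(H_m)\le Z_k(G_j)+C$. So Lemma \ref{lem:FS} applies at each of the finitely many potentials $w_j$. As $\FS_k(G_j)\to w_j$ uniformly, \eqref{eq:HG} gives $d_2(u_{k,m+1},w_j)^2\le C\tau$. Together with \eqref{eq:wc} and $u_{k,0}=c_0$, this yields
$$
\limsup_{k\to\infty}\max_{m\sigma_k\le t_*}d_2(u_{k,m},c_{m\sigma_k})\le C\sqrt\tau+\sup_{|t-t'|\le3\tau}d_2(c_t,c_{t'}),
$$
where $t,t'\in[0,t_*+1]$. Letting $p\to\infty$, we conclude by the continuity of the flow.
\end{proof}

\section{Smooth convergence of Donaldson's iteration}\label{sec:smooth}

To prove Theorem \ref{thm:smooth} we follow the strategy of \cite{Don01,Fine10}: we construct approximate solutions of high order and then compare in $\cB_k$. Fine uses the fact that the balancing flow does not increase distances. The substitute for $T_k$ is the following lemma. Near a smooth metric $\|M-I\|_\infty$ is of order $1/k$, and we take about $k^2$ steps, so it is essential that the error is quadratic.

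\begin{lemma}\label{lem:Lip}
If $\eps:=\|M(H)-I\|_\infty\le1/20$, then the differential of $T_k$ at $H$ has norm at most $1+4\eps^2$ with respect to $d_k$.
\end{lemma}

\begin{proof}
Let $u=\FS_k(H)$ and let $A$ be a tangent vector at $H$. Differentiating the measure $e^{-ku}\mu_u$ and integrating by parts gives
$$
\frac d{ds}\Big|_{s=0}T_k(\exp_HsA)=-kH\big((\cQ A)\cdot,\cdot\big),
$$
where the operator $\cQ$ is defined by
$$
\langle\cQ A,B\rangle=\int_X\Big(\widehat A\widehat B+\frac1k\operatorname{Re}\langle\partial\widehat A,\partial\widehat B\rangle_{\omega_u}\Big)d\mu_u .
$$
So the image of $A$ has length $\|M^{-1/2}(\cQ A)M^{-1/2}\|_2$.

Let $\cM A:=\frac12(MA+AM)$. The operators $\cQ$ and $\cM$ are symmetric, and the spectrum of $\cM$ lies in $[1-\eps,1+\eps]$. By \eqref{eq:symbol},
$$
0\le\langle\cQ A,A\rangle\le\Tr A^2M=\langle\cM A,A\rangle .
$$
Thus $\cL:=\cM-\cQ$ satisfies $0\le\cL\le1+\eps$. In a basis where $M$ is diagonal with entries $m_i$, the map $B\mapsto M^{-1/2}(\cM B)M^{-1/2}$ multiplies the $(i,j)$ entry by $(m_i+m_j)/(2\sqrt{m_im_j})\le1+\eps^2$. Since $\cQ A=\cM(A-\cM^{-1}\cL A)$, we get
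$$
\|M^{-1/2}(\cQ A)M^{-1/2}\|_2\le(1+\eps^2)\|A-\cM^{-1}\cL A\|_2 .
$$
Put $x=\|A\|_2$ and $y=\|\cL A\|_2$. Then $\langle A,\cL A\rangle\ge y^2/(1+\eps)$, and therefore
\begin{align*}
\|A-\cM^{-1}\cL A\|_2^2&\le x^2-\frac{2y^2}{1+\eps}+\frac{2\eps xy}{1-\eps}+\frac{y^2}{(1-\eps)^2}\\
&\le x^2-\frac{y^2}2+3\eps xy\le\Big(1+\frac92\eps^2\Big)x^2 .
\end{align*}
The lemma follows.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $w$ range over a compact subset of $\cH$, and put $G=\Hilb_k(w)$. For large $k$, if $d_k(H,G)\le k^{-2}N^{-1/2}$, then
$$
d_k(T_kH,T_kG)\le(1+Ck^{-2})\,d_k(H,G).
$$
\end{lemma}

\begin{proof}
Note that $\|\log M(H)\|_\infty=k\,d_{k,\infty}(H,T_kH)$. By Lemma \ref{lem:asymp} this is at most $C/k$ at $G$. Let $H'$ move along the geodesic from $G$ to $H$. As long as $\|M-I\|_\infty\le1/20$ between $G$ and $H'$, Lemma \ref{lem:Lip} gives $d_k(T_kH',T_kG)\le2d_k(H',G)$. The triangle inequality for $d_{k,\infty}$ then gives
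$$
\|\log M(H')\|_\infty\le\frac Ck+3k\sqrt N\,d_k(H',G)\le\frac{C+3}k .
$$
By continuity this holds on the whole geodesic when $k$ is large. Now apply Lemma \ref{lem:Lip} again, with $\eps=O(1/k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Fix $q=2n+r+2$. We look for smooth functions $\eta_1,\dots,\eta_q$ on $X\times[0,t_*]$, independent of $k$ and vanishing at $t=0$, such that $w_t:=c_t+\sum_{j=1}^qk^{-j}\eta_j(t)$ satisfies
\begin{equation}\label{eq:approx}
w_{t+\sigma_k}-\FS_k\circ\Hilb_k(w_t)=O(k^{-q-3})\quad\text{in }C^{r+2},
\end{equation}
uniformly for $0\le t\le t_*-\sigma_k$. By Lemma \ref{lem:TYZ} and Taylor's formula, the left hand side has an expansion in powers of $1/k$ starting at $k^{-2}$. The coefficient of $k^{-2}$ vanishes by \eqref{eq:CF}. For $1\le j\le q$ the coefficient of $k^{-j-2}$ is
$$
\tfrac12\big(\partial_t\eta_j-R'(c_t)\eta_j\big)-\Psi_j,
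$$
where $\Psi_j$ is a smooth function determined by $c$ and $\eta_1,\dots,\eta_{j-1}$. The linearized scalar curvature $R'(c_t)$ equals $-\Delta_{c_t}^2$ up to terms of lower order. So the vanishing of this coefficient is a linear parabolic equation for $\eta_j$, which has a smooth solution with zero initial value. This gives \eqref{eq:approx} by induction on $j$.

For large $k$ the potentials $w_t$ lie in a fixed compact subset of $\cH$. Put $G_m:=\Hilb_k(w_{m\sigma_k})$ and $e_m:=d_k(H_m,G_m)$, so that $e_0=0$. By \eqref{eq:approx}, the measures which define $T_kG_m$ and $G_{m+1}$ differ by a factor $e^{O(k^{-q-2})}$. Hence $d_k(T_kG_m,G_{m+1})\le Ck^{-q-3}$. As long as $e_m\le k^{-2}N^{-1/2}$, Lemma \ref{lem:stable} gives
$$
e_{m+1}\le(1+Ck^{-2})e_m+Ck^{-q-3}.
$$
There are at most $2t_*k^2$ steps, and $N\le Ck^n$. So by induction $e_m\le Ck^{-q-1}$ whenever $m\sigma_k\le t_*$ and $k$ is large.

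Let $w=w_{m\sigma_k}$, and let $(s_i)$ be a $G_m$-orthonormal basis of eigenvectors of $k\log_{G_m}H_m$, with eigenvalues $\lambda_i$. Then $|\lambda_i|\le k\sqrt Ne_m\le Ck^{n/2-q}$, and
$$
\FS_k(H_m)-\FS_k(G_m)=\frac1k\log\Big(1+\frac1{N\rho_k(w)}\sum_i(e^{\lambda_i}-1)|s_i|^2_{h^k}e^{-kw}\Big).
$$
The Cauchy estimates on balls of radius $k^{-1/2}$ bound the $C^r$ norm of $|s_i|^2_{h^k}e^{-kw}$ by $Ck^{n+r}$. By the choice of $q$, the difference above is $O(k^{-1})$ in $C^r$. Finally, $\FS_k(H_m)=u_{k,m+1}$, while $\FS_k(G_m)=c_{(m+1)\sigma_k}+O(k^{-1})$ in $C^r$ by \eqref{eq:approx}. This proves the theorem.
\end{proof}

\section{The case of the balancing flow}\label{sec:balancing}

The continuous time version of Donaldson's iteration is the balancing flow
\begin{equation}\label{eq:bal}
\dot H_t=-\nabla Z_k(H_t),\qquad H_0=\Hilb_k(u_0).
\end{equation}
Fine \cite{Fine10} proved that it converges to the Calabi flow on any interval where the latter is smooth. Our argument shows that convergence in $d_2$ continues beyond that interval.

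\begin{theorem}\label{thm:bal}
For every $u_0\in\cH$ and $t_*>0$, the solution of \eqref{eq:bal} satisfies
$$
\lim_{k\to\infty}\ \sup_{0\le t\le t_*}d_2(\FS_k(H_t),c_t)=0 .
$$
\end{theorem}

\begin{proof}
Since $Z_k$ is convex, the speed $\|\nabla Z_k(H_t)\|_2$ is nonincreasing. By Lemma \ref{lem:asymp} it is bounded independently of $k$. So the flow exists for all time, and $d_k(H_0,H_t)$ and $Z_k(H_0)-Z_k(H_t)$ lie in $[0,Ct]$. By Lemma \ref{lem:Z}, for any $G\in\cB_k$,
$$
\frac d{dt}\,\tfrac12d_k(H_t,G)^2=\langle\nabla Z_k(H_t),\log_{H_t}G\rangle\le Z_k(G)-Z_k(H_t).
$$
As $Z_k(H_t)$ is nonincreasing, the sequence $H_{m\sigma_k}$ satisfies the conclusions of Proposition \ref{prop:bounds} with $a_m=0$. The proof of Theorem \ref{thm:main} therefore gives \eqref{eq:HG} for this sequence. The bound on the speed extends it to all $t\le t_*$, and the last paragraph of that proof applies to $H_t$.
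\end{proof}

\begin{remark}
After the first singular time our argument gives no rate in $k$, because the Bergman expansion is used at potentials $w_j$ whose derivatives are not controlled as $\tau\to0$. We do not know whether the convergence is smooth on later intervals where the weak flow is smooth.
\end{remark}

\end{document}
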